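\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand\Max{\operatorname{Max}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Sec{\operatorname{Sec}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Sp{\mathrm{Sp}}
\newcommand\FA{\mathrm{A}}
\newcommand\ZZ{\mathbb Z}
\newcommand\QQ{\mathbb Q}
\newcommand\RR{\mathbb R}
\newcommand\CC{\mathbb C}
\newcommand\TT{\mathbb T}
\newcommand\EE{\mathbb E}
\newcommand\rt{\mathsf E}
\newcommand\cells{\mathcal C}
\newcommand\boxes{\mathcal B}
\newcommand\norm[1]{\|#1\|}

\begin{document}

\title{Localizability and arithmetic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the localizable completions of Fell bundles introduced by Resende. For every saturated Fell bundle on an \'etale groupoid $G$, Hausdorff or not, we prove that a compatible completion $A$ is localizable if and only if the quantale map $\Max A\to\Omega(G)$ is semiopen. Our main result is that these conditions can fail for the reduced C*-algebra of a group. If $\Gamma$ is $\SL_3(\ZZ)$, $\Sp_4(\ZZ)$, or any arithmetic group in an almost $\QQ$-simple group of $\QQ$-rank at least two, there are $a\in C_r^*(\Gamma)$ and $u$ in the Fourier algebra $\FA(\Gamma)$ which have disjoint supports and satisfy $\langle u,a\rangle\ne0$. Hence $C_r^*(\SL_k(\ZZ))$ is localizable only for $k\le 2$, and some principal minimal groupoids have no localizable completion. It also follows that $u\notin\overline{u\FA(\Gamma)}$, which answers a question going back to Eymard, and that the spectral theorem for weak*-closed bimodules over Cartan subalgebras is false in general.
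\end{abstract}

\tableofcontents

\section{Introduction}

Can an element of an operator algebra of sections be recovered from pieces that lie inside its support? This question has come up in three subjects. In quantale theory, Resende \cite{Res} attaches a map $p:\Max A\to\Omega(G)$ to a saturated Fell bundle on an \'etale groupoid $G$ and a compatible completion $A$ of its convolution algebra, and calls $A$ \emph{localizable} when the answer is yes. His results on quantic bundles rest on this hypothesis. For continuous second countable bundles on \emph{compact} Hausdorff groupoids he proves that $A$ is localizable exactly when it is the reduced C*-algebra \cite[Theorem 4.8]{Res}. He conjectures that reduced C*-algebras are localizable well beyond the compact case, and leaves open whether $A$ is localizable whenever $p$ is semiopen. In harmonic analysis the question goes back to Eymard \cite{Eym}, and asks whether every element $u$ of a Fourier algebra $\FA(\Gamma)$ lies in the closure of $u\FA(\Gamma)$. For discrete $\Gamma$ this is equivalent to spectral synthesis for all subsets \cite{KL}. For von Neumann algebras it is the spectral theorem for bimodules stated by Muhly, Saito and Solel \cite{MSS}, whose proof has a gap and whose general validity has remained open \cite{CPZ,CS}.

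Localizability is now known for the reduced C*-algebras of amenable groupoids \cite{BEFPR,LQH}, of weakly amenable groupoids \cite{Pac,AAK}, and of actions of groups with the approximation property (AP) of Haagerup and Kraus \cite{CN}. It is also known under rapid decay combined with a Haagerup-type condition \cite{FK,BK}. The counterexamples that we know of all come from a failure of inner exactness (see \cite{FK,AAK,BK}), which cannot occur for a group or a minimal groupoid. The groups $\SL_3(\ZZ)$ and $\Sp_4(\ZZ)$ lack the AP \cite{LS,HL}, and a recent preprint \cite{BAP} shows that $C_r^*(\SL_3(\ZZ))$ lacks even the Banach space approximation property. These results exclude linear approximation schemes. They do not decide localizability, where the approximants may depend in any way on the element being approximated.

The purpose of this paper is to show that localizability fails for these groups, and with it the other two statements. To our knowledge no group was previously known to fail either localizability or Eymard's condition.

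\paragraph{Overview.}
In section~\ref{sec:prelim} we fix terminology and define an \emph{obstructing pair} for a group $\Gamma$: elements $a\in C_r^*(\Gamma)$ and $u\in\FA(\Gamma)$ with disjoint supports and nonzero pairing. In section~\ref{sec:semiopen} we prove that semiopenness and localizability are equivalent, without any compactness, separation or countability assumption on the arrows of $G$ (Theorem~\ref{thm:semiopen}).

Sections~\ref{sec:cells} and~\ref{sec:pairs} contain the main result, that $\SL_3(\ZZ)$ and $\Sp_4(\ZZ)$ have obstructing pairs (Theorem~\ref{thm:main}). In section~\ref{sec:cells} we construct probability measures $\mu_n$ that tend to infinity and whose successive differences are sums of small \emph{cells}, each supported on a coset of a nilpotent subgroup (Theorem~\ref{thm:chain}). The use of products of averages over root subgroups, and the scheme of changing one factor at a time and then reversing the order, are due to Oppenheim \cite{Opp}; see also \cite{LaSa}, and \cite{BAP}, which applies these averages to $C_r^*(\SL_3(\ZZ))$. Our modification is that every cell contains an average of length at least $2^{n^2}$, while there are only $2^{O(n)}$ cells. In section~\ref{sec:pairs} we use this room to modulate the cells by Gaussian processes. This produces random $a$ and $u$ whose values at each distant point are independent. We then condition $a$ on the event that $u$ is small, thin out its support, and delete $u$ on what is left.

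In section~\ref{sec:consequences} we deduce that arithmetic groups of $\QQ$-rank at least two, and their measure preserving actions, have no localizable completion (Theorem~\ref{thm:arithmetic}). This determines all the localizable completions for $\SL_k(\ZZ)$ and $\Sp_{2k}(\ZZ)$ (Corollary~\ref{cor:range}), and shows that inner exactness is not sufficient even for principal groupoids (Corollary~\ref{cor:principal}). The applications to Fourier algebras and Cartan bimodules are Theorems~\ref{thm:eymard} and~\ref{thm:mss}. The probabilistic inequalities that we need are in two appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Completions and quantale maps}

We follow the terminology of \cite{Res}, and cite the numbering of its arXiv version. Let $G$ be an \'etale groupoid with locally compact Hausdorff unit space, and $\pi:E\to G$ a saturated upper semicontinuous Fell bundle. The convolution algebra $\Sec_c(G,E)$ is spanned by the spaces $C_c(V,E)$, where $V$ runs over the open bisections and sections are extended by zero. A \emph{compatible completion} $A$ is its completion in a C*-norm that dominates the supremum norm and equals it on each of these spaces. Evaluation at $g\in G$ extends continuously to $A$, and we denote it by $a\mapsto a(g)$.

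Let $\Max A$ be the quantale of closed subspaces of $A$, and $\Omega(G)$ that of open subsets of $G$. The map $p:\Max A\to\Omega(G)$ is defined by letting $p^*(U)$ be the closed span of the spaces $C_c(V,E)$ with $V\subset U$. It is \emph{semiopen} if $p^*$ has a left adjoint, equivalently if $p^*$ preserves all meets. Put
\[
\sigma(a)=\operatorname{int}\{g\mid a(g)\neq0\}\;,\qquad
\gamma(U)=\overline{\operatorname{span}}\{a\in A\mid\sigma(a)\subset U\}\;.
\]
Elements of $p^*(U)$ vanish outside $U$, so $p^*(U)\subset\gamma(U)$. The completion is \emph{localizable} if $p^*=\gamma$. We use the following consequence of \cite[Theorems 3.10 and 4.3]{Res}: for a continuous second countable bundle on a Hausdorff groupoid, only the reduced C*-algebra can be localizable.

\subsection{Discrete groups}

Let $\Gamma$ be a countable group with left regular representation $\lambda$. We view elements of $C_r^*(\Gamma)$ as functions on $\Gamma$, and $\norm{\cdot}$ denotes the reduced norm. The \emph{Fourier algebra} $\FA(\Gamma)$ consists of the functions $u(g)=\langle\lambda(g)\xi,\xi'\rangle$ with $\xi,\xi'\in\ell^2(\Gamma)$, and $\norm u_\FA$ is the infimum of $\norm\xi_2\norm{\xi'}_2$. It is the predual of the group von Neumann algebra \cite{Eym}. Finitely supported functions are dense in it, and $\norm u_\FA\le\norm u_2$. The pairing satisfies $|\langle u,a\rangle|\le\norm u_\FA\norm a$, and it equals $\sum_g u(g)a(g)$ if $u$ or $a$ is finitely supported. For both norms, left and right translations, multiplication by characters, and extension by zero from a subgroup are isometric, and restriction to a subgroup is contractive.

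An \emph{obstructing pair} for $\Gamma$ consists of $a\in C_r^*(\Gamma)$ and $u\in\FA(\Gamma)$ such that
\[
u(g)a(g)=0\quad\text{for all }g\in\Gamma\;,\qquad\langle u,a\rangle\neq0\;.
\]

\begin{lemma}\label{lem:subgroups}
Let $\Lambda$ be a subgroup of $\Gamma$. If $\Lambda$ has an obstructing pair then so does $\Gamma$. The converse holds if $\Lambda$ has finite index.
\end{lemma}

\begin{proof}
For the first statement extend by zero. For the second, let $g_1,\dots,g_k$ represent the left cosets. Then $\langle u,a\rangle=\sum_j\langle u(g_j\,\cdot)|_\Lambda,a(g_j\,\cdot)|_\Lambda\rangle$, by continuity from finitely supported $a$, and one of the terms is nonzero.
\end{proof}

\section{Semiopen maps versus localizable completions}\label{sec:semiopen}

In this section $A$ is a compatible completion of an arbitrary saturated Fell bundle $\pi:E\to G$. Since $G$ is locally Hausdorff, its points are closed.

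\begin{lemma}\label{lem:point}
For all $g\in G$ we have $p^*(G\setminus\{g\})=\{a\in A\mid a(g)=0\}$.
\end{lemma}

\begin{proof}
Only the inclusion $\supset$ needs proof. Let $a(g)=0$ and $\varepsilon>0$. Choose a finite sum $s=\sum s_i$ with $s_i\in C_c(V_i,E)$, the $V_i$ open bisections, and $\norm{a-s}<\varepsilon$. The terms with $g\notin V_i$ belong to $p^*(G\setminus\{g\})$. If there are other terms, let $s'$ be their sum. It is continuous near $g$ and $\norm{s'(g)}=\norm{s(g)}<\varepsilon$. By upper semicontinuity, $g$ has an open neighborhood $V$, contained in every $V_i$ that contains $g$, on which $\norm{s'(\cdot)}<\varepsilon$. Take $\phi\in C_c(V)$ with $0\le\phi\le1$ and $\phi=1$ near $g$. Then $(1-\phi)s_i\in C_c(V_i\setminus\{g\},E)$ whenever $g\in V_i$, and $\phi s'\in C_c(V,E)$ has norm at most $\varepsilon$. So $a$ is within $2\varepsilon$ of $p^*(G\setminus\{g\})$.
\end{proof}

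\begin{theorem}\label{thm:semiopen}
The following conditions are equivalent:
\begin{enumerate}
\item $A$ is localizable;
\item $p$ is semiopen;
\item $a\in p^*(\sigma(a))$ for all $a\in A$.
\end{enumerate}
\end{theorem}

\begin{proof}
($1\Rightarrow2$) For $V\in\Max A$, the condition $\bigcup_{a\in V}\sigma(a)\subset U$ implies $V\subset\gamma(U)$ and is implied by $V\subset p^*(U)$. So if $p^*=\gamma$ this union defines a left adjoint of $p^*$.

($2\Rightarrow3$) Let $Z=\{g\mid a(g)=0\}$. The meet in $\Omega(G)$ of the sets $G\setminus\{g\}$, $g\in Z$, is $\sigma(a)$. By Lemma~\ref{lem:point}, $a\in\bigcap_{g\in Z}p^*(G\setminus\{g\})=p^*(\sigma(a))$.

($3\Rightarrow1$) If $\sigma(a)\subset U$ then $a\in p^*(U)$. Hence $\gamma(U)\subset p^*(U)$.
\end{proof}

\section{Root subgroups and cells}\label{sec:cells}

Throughout this section and the next, either $m=3$ and $\Gamma=\SL_3(\ZZ)$, or $m=4$ and $\Gamma=\Sp_4(\ZZ)\subset\SL_4(\ZZ)$, for the form $\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$. We put $d=m-1$. For a matrix $g$ let $|g|$ be the larger of the operator norms of $g$ and $g^{-1}$, and let $\Gamma_R=\{g\in\Gamma\mid |g|\le R\}$.

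The letter $C$ denotes absolute constants, which may change from line to line. Our objects will have a \emph{level} $n\ge100$, and
\[
\alpha\preceq\beta\quad\text{means}\quad\alpha\le2^{Cn}\beta\ \text{ for all sufficiently large }n\;,
\]
uniformly in the objects of level $n$ involved. Products of measures on $\Gamma$ are convolutions.

\subsection{Frames}

In terms of matrix units, let
\begin{align*}
(\rt_0,\rt_1,\rt_2)&=(e_{12},\ e_{13},\ e_{23})&&\text{if }m=3\;,\\
(\rt_0,\rt_1,\rt_2,\rt_3)&=(e_{24},\ e_{14}+e_{23},\ e_{13},\ e_{12}-e_{43})&&\text{if }m=4\;,
\end{align*}
and let $\rt_{j+m}$ be the transpose of $\rt_j$. The maps $x_j(k)=1+k\rt_j$, with $j\in\ZZ/2m$ and $k\in\ZZ$, parametrize the root subgroups in their cyclic order.

A \emph{frame} is a pair $(i,\epsilon)$ with $i\in\ZZ/2m$ and $\epsilon=\pm1$, where $i$ is even if $m=4$. For a frame, the root subgroups with indices $i,i+\epsilon,\dots,i+(d-1)\epsilon$ generate a group $N\cong\ZZ^d$, which is normalized by $x(k):=x_{i+d\epsilon}(k)$. For suitable signs the elements of $N$ are
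\[
[y]=1+y_0\rt_i\pm y_1\rt_{i+\epsilon}\pm y_2\rt_{i+2\epsilon}\;,\qquad y\in\ZZ^d\;,
\]
with $[y][y']=[y+y']$ and
\begin{equation}\label{eq:conj}
x(k)\,[y]\,x(-k)=[\,y_0,\ y_1+ky_0,\ y_2+2ky_1+k^2y_0\,]\;.
\end{equation}
The coordinate $y_2$ is omitted when $m=3$. On the group $H=N\rtimes x(\ZZ)$ the function $[y]x(k)\mapsto y_0$ is a homomorphism to $\ZZ$, and it equals the matrix entry at the position of the matrix unit $\rt_i$. For the frame $(0,1)$ these facts are checked by multiplying matrices. The other frames are obtained from it by conjugating with signed permutation matrices in $\Gamma$ and taking inverse transposes.

\paragraph{Short and long averages.}
Put
\[
S_n=2^{20n}\;,\qquad L_n=2^{n^2}\;,\qquad I_n=\ZZ\cap(L_n,2L_n]\;.
\]
Define heights by $h_j=j+1$ for $0\le j\le m-2$, $h_{m-1}=1$, and $h_{j+m}=h_j$. At level $n$, let $t_j$ be the uniform probability measure on $\{x_j(k)\mid|k|\le S_n^{2h_j-1}\}$, let $Y_j$ be the one on $x_j(I_n)$, and let $T_j=t_jY_j$. The same measures at level $n+1$ are written $t_j',Y_j',T_j'$. A bar, as in $\bar t_j$, stands for either the primed or the unprimed measure. Since $S_{n+1}^5\le L_{n+1}$, all these measures are supported on parameters $|k|\le3L_{n+1}$.

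\begin{lemma}\label{lem:nilpotent}
Let $(i,\epsilon)$ be a frame, $Y=\bar Y_i$ and $X=\bar t_{i+d\epsilon}$. Let each of $\nu,\nu'$ be a product of $d-1$ factors, the $j$-th being $\bar t_{i+j\epsilon}$ or $\bar T_{i+j\epsilon}$. Then
\[
\norm{Y(\nu-\nu')X}\le C2^{-n}\quad\text{and}\quad\norm{X(\nu-\nu')Y}\le C2^{-n}\;.
\]
\end{lemma}

\begin{proof}
The argument is unaffected by replacing the measures with their adjoints, so we treat only the first product. We have $C_r^*(H)=C(\TT^d)\rtimes\ZZ$, where by \eqref{eq:conj} the action is
\[
\theta^{(k)}=(\theta_0+k\theta_1+k^2\theta_2,\ \theta_1+2k\theta_2,\ \theta_2)\;.
\]
For $m=3$ read $\theta_2=0$. Let $F\in C(\TT^d)$ be the Fourier transform of $Y(\nu-\nu')$, so $|F|\le2$. Let $l\ge S_n$ be the cardinality of the support of $X$. The measure $XX^*$ is supported on $|k|<l$ and bounded by $1/l$. Represent $FXX^*F^*$ on $\ell^2(\ZZ)$ along each orbit. The Schur test gives
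\begin{equation}\label{eq:schur}
\norm{FX}^2\le\sup_\theta\frac1l\sum_{|k|<l}|F(\theta)|\,|F(\theta^{(k)})|\;.
\end{equation}

Let $\Theta=\{|F|>2^{-2n}\}$ and let $\theta\in\Theta$, with coordinates in $[-\frac12,\frac12]$. The uniform measure on $l'$ consecutive integers has Fourier transform at most $1/(2l'|\vartheta|)$ at $\vartheta\in[-\frac12,\frac12]$. Also, both $\hat\nu(\theta)$ and $\hat\nu'(\theta)$ are within $CL_{n+1}\rho$ of $1$, where $\rho=\max(|\theta_1|,|\theta_2|)$. Hence
\[
|\theta_0|\le2^{2n}/L_n\;,\qquad 2^{-2n}/(CL_{n+1})\le\rho\le2^{2n}/S_n\;.
\]
Suppose that $1\le k\le2^{8n}$ and $\theta^{(k)}\in\Theta$. Then $k\theta_1+k^2\theta_2$ has modulus at most $2^{1-2n}$, and it is within $\delta=2^{2n+1}/L_n$ of an integer. So $k|\theta_1+k\theta_2|\le\delta$. If $|\theta_1+k\theta_2|\ge\rho/2$ this gives $k\le2\delta/\rho$. Otherwise $|k\theta_2|\ge\rho/2$, and it gives $|k+\theta_1/\theta_2|\le2\delta/\rho$. Since $\delta/\rho\le C2^{6n}$, there are at most $C2^{6n}$ such $k$.

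It follows that any orbit visits $\Theta$ at most $C2^{6n}$ times during $2^{8n}$ consecutive steps. So the right side of \eqref{eq:schur} is at most $C2^{-2n}$.
\end{proof}

\subsection{Cells and boxes}

Let $W_n$ be the set of products of $2m$ elements $x_j(k)$ with $|k|\le S_{n+1}^5$. Then $\#W_n\preceq1$, and $|w|\preceq1$ for $w\in W_n$.

A \emph{cell} $c$ of level $n$ consists of a frame $(i,\epsilon)$, elements $w,w'\in W_n$, and a function
\[
f_c=q\,\delta_w\,h\,\delta_{w'}\;,\qquad -1\le q\le1\;,
\]
where $h$ is $\bar Y_i$ or one of the two products in Lemma~\ref{lem:nilpotent}. For every $g\in\Gamma$ let $\ell_c(g)$ be the entry of $w^{-1}gw'^{-1}$ at the position of $\rt_i$. This is a linear function of the matrix $g$, and $|\ell_c(g)|\preceq|g|$. As $\ell_c(w\,\cdot\,w')$ is a homomorphism on $H$, multiplication by $e^{2\pi\sqrt{-1}\,\theta\ell_c}$ preserves both $\norm\cdot$ and $\norm\cdot_\FA$ for functions supported in $wHw'$.

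A \emph{box} of level $n$ is a parametrized set
\[
B=\Bigl\{v\Bigl(1+\sum_{j\in J}y_j\rt_j\Bigr)v'\ \Big|\ y_j\in I^{(j)}\Bigr\}\;,
\]
where $v,v'\in W_nW_n$, each $I^{(j)}$ is $I_n$ or $I_{n+1}$, and $J$ is a nonempty set of indices of root subgroups in the group $N$ of some frame. The set $\boxes_n$ of boxes of level $n$ satisfies $\#\boxes_n\preceq1$.

\begin{lemma}\label{lem:cell}
Every cell $c$ of level $n$ satisfies
\begin{equation}\label{eq:cell}
|f_c|\le2\sum_{B\in\boxes_n}\frac{1_B}{\#B}\;,\qquad
\sum_{y\in\ZZ}\norm{f_c1_{\{\ell_c=y\}}}_1^2\le\frac4{L_n}\;.
\end{equation}
Moreover there is a finitely supported function $\psi_c:\Gamma\to[0,1]$ which equals $1$ on $\supp f_c$, has $\norm{\psi_c}_\FA\le64$, and whose support consists of elements $g\in wHw'$ with $|\ell_c(g)|\ge L_n/2$ and $|g|\preceq L_n$.
\end{lemma}

\begin{proof}
Up to the factor $q$, the function $f_c$ is a probability measure or a difference of two. Expanding the short averages writes each of these measures as a convex combination of uniform measures on boxes. Under each of them $\ell_c$ is uniformly distributed on $I_n$ or $I_{n+1}$. This proves \eqref{eq:cell}.

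To construct $\psi_c$ we may translate and assume $w=w'=1$. Put $R=S_{n+1}^5$ and
\[
Q=\{[y]x(k)\mid |k|\le R,\ |y_j|\le3L_{n+1}(2R)^j\}\;.
\]
By \eqref{eq:conj}, $Q$ contains $\supp h$, and $QQ$ lies in the set obtained by multiplying all the bounds by $4$. So $\#(QQ)\le4^4\#Q$. The function $\phi(g)=\#(gQ\cap QQ)/\#Q$ equals $1$ on $Q$, and $\norm\phi_\FA\le16$. Its support $QQQ^{-1}$ consists of elements $[y]x(k)$ with $|k|\preceq1$ and $|y_j|\preceq L_n$, and these satisfy $|g|\preceq L_n$. Let $\chi$ be the trapezoid on $\ZZ$ which is $1$ on $|y|\le L_n/2$ and $0$ on $|y|\ge L_n$. It is the Fourier transform of a de la Vall\'ee Poussin kernel, of $L^1$-norm at most $3$. Then $\psi_c=\phi\cdot(1-\chi\circ\ell_c)$ has the required properties.
\end{proof}

\begin{lemma}\label{lem:shells}
If $g$ belongs to a box of level $n$, or to $\supp\psi_c$ for a cell of level $n$, then $\bigl|\log_2|g|-n^2\bigr|\le Cn$. Consequently two such sets can meet only if their levels differ by at most a constant. If $n$ is large and $B\in\boxes_n$ meets $\supp\psi_c$, then $\ell_c$ is a nonconstant affine function of the parameters of $B$.
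\end{lemma}

\begin{proof}
In both cases $L_n\preceq|g|\preceq L_n$, which is the first statement. The second holds because $|n^2-n'^2|\le C(n+n')$ implies $|n-n'|\le C$. For the third, $\ell_c$ is affine in the parameters because it is linear in $g$. If it were constant on $B$, it would equal its value at $y=0$, and $|\ell_c(vv')|\preceq1$. But $|\ell_c|\ge L_{n-C}/2$ at some point of $B$.
\end{proof}

\subsection{A sequence of measures}

Define a probability measure of level $n$ by
\[
\mu_n=t_0\cdots t_{m-3}\,T_{m-2}\,t_{m-1}\cdots t_{2m-1}\;.
\]
Because of the factor $Y_{m-2}$, we have $\norm{\mu_n}_\infty\le1/L_n$.

\begin{theorem}\label{thm:chain}
For each $n\ge100$ there is a nonempty family $\cells_n$ of cells of level $n$ such that
\[
\mu_n-\mu_{n+1}=\sum_{c\in\cells_n}f_c\;,\qquad\sum_{c\in\cells_n}\norm{f_c}\le C2^{-n}\;,\qquad\#\cells_n\preceq1\;.
\]
\end{theorem}

\begin{proof}
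Write $\mu\sim\mu'$ if $\mu-\mu'$ has a decomposition of this kind. We pass from $\mu_n$ to $\mu_{n+1}$ by a bounded number of moves of two types. Each move starts and ends with a word of $2m$ letters, of which one, the \emph{head}, is a $\bar T_j$, and the others are of the form $\bar t_j$.

\emph{Advancing the head.} If $(i,1)$ is a frame, then inside such a word
\begin{align*}
\cdots\bar t_{i-1}\,\bar T_i\,\bar t_{i+1}\cdots\bar t_{i+d-1}\,\bar t_{i+d}\cdots
&\sim\ \cdots\bar t_{i-1}\,\bar T_i\,T'_{i+1}\cdots T'_{i+d-1}\,\bar t_{i+d}\cdots\\
&\sim\ \cdots\bar t_{i-1}\,t'_i\cdots t'_{i+d-2}\,T'_{i+d-1}\,\bar t_{i+d}\cdots\;.
\end{align*}
Indeed, the first difference has the form $\alpha\,\bar Y_i(\nu-\nu')\bar t_{i+d}\,\alpha'$ for the frame $(i,1)$. The second has the form $\alpha\,\bar t_{i-1}(\nu-\nu')Y'_{i+d-1}\,\alpha'$ for the frame $(i+d-1,-1)$. In both cases $\alpha,\alpha'$ are probability measures on $W_n$, so we expand them and apply Lemma~\ref{lem:nilpotent}. The same move is valid with all the words written from right to left. It advances the index of the head by $m-2$, and the letters it passes become primed.

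\emph{Reversing both halves.} We claim that
\[
\norm{\bar t_0\bar t_1\cdots\bar t_{m-1}-\bar t_{m-1}\cdots\bar t_1\bar t_0}_1\le C/S_n\;,
\]
where each letter is the same in both products. Use the frame $(0,1)$. Moving $x(k)$ from the right of $[y]$ to its left applies the shear \eqref{eq:conj}, with $-k$, to $y$. This changes $y_1$ by at most $S_{n+1}^2$ and $y_2$ by at most $3S_{n+1}^4$, while these coordinates range over intervals of lengths at least $S_n^3$ and $S_n^5$. The claim follows. The frame $(m,1)$ gives the same estimate for the indices $m,\dots,2m-1$.

The root subgroups $m-2$ and $2m-2$ are central in the groups generated by their respective halves. So if the head has one of these two indices, its factor $\bar Y$ can be moved to an end of the word. Reversing both halves then changes the word by $\bar Y\alpha$ or $\alpha\bar Y$, with $\alpha$ supported in $W_n$ and $\norm\alpha_1\le C/S_n$. This is a sum of cells with $h=\bar Y$, of total norm at most $C/S_n$.

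Now start from $\mu_n$, advance the head $m/(m-2)$ times, and reverse both halves:
\begin{align*}
\mu_n&\sim t_0\cdots t_{m-3}\,t'_{m-2}\cdots t'_{2m-3}\,T'_{2m-2}\,t_{2m-1}\\
&\sim(t'_{m-1}t'_{m-2}t_{m-3}\cdots t_0)(t_{2m-1}T'_{2m-2}t'_{2m-3}\cdots t'_m)\;.
\end{align*}
Read from right to left, the last word has indices $m,m+1,\dots,3m-1$. Advancing the head $m/(m-2)$ times leftwards brings it to the index $3m-2\equiv m-2$ and makes every letter primed. Reversing both halves again gives $\mu_{n+1}$.
\end{proof}

From now on only the cells in the families $\cells_n$ are considered. Writing $\mu=\mu_{100}$, we have the locally finite decomposition
\begin{equation}\label{eq:telescope}
\sum_cf_c(g)=\mu(g)\qquad(g\in\Gamma)\;.
\end{equation}

\section{From cells to obstructing pairs}\label{sec:pairs}

Let $\eta_n=2^{-\kappa n}$ and $M_n=2^{\kappa'n}$, where $\kappa,\kappa'$ are positive integers to be chosen at the end. The constant implicit in $\preceq$ will not depend on $\kappa$ or $\kappa'$, although the meaning of ``sufficiently large $n$'' may. For example, $M_{n+C}\preceq M_n$, and $M_n^3\le L_n$ for large $n$. We put $R_n=L_n^2$, so that for large $n$ the boxes and cells of level $n$ are supported in $\Gamma_{R_n}$.

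\subsection{Two random series}

For $c\in\cells_n$ put
\[
\beta_c=\norm{f_c}+2^{-n}/\#\cells_n\;,\qquad\omega_c=2^{n/2}\beta_cM_n^{-1/2}\;.
\]
Then $\sum_{c\in\cells_n}\beta_c\le C2^{-n}$ and $1\preceq\beta_c\preceq1$. For $1\le k\le M_n$ take standard real Gaussians $\xi_{c,k},\xi'_{c,k}$ and a uniform $\theta_{c,k}\in[0,1]$, all independent. For $y\in\ZZ$ let
\[
\zeta_{c,k}(y)=\xi_{c,k}\cos(2\pi\theta_{c,k}y)+\xi'_{c,k}\sin(2\pi\theta_{c,k}y)\;,\qquad
\zeta_c=M_n^{-1/2}\sum_k\zeta_{c,k}\;.
\]
Conditionally on the family $\theta$ of all frequencies, the $\zeta_c$ are independent centered Gaussian processes, with covariance $r_c(y-y')$ given by
\[
r_c(y)=M_n^{-1}\sum_k\cos(2\pi\theta_{c,k}y)\;.
\]
We have $r_c(0)=1$. For $y\neq0$, $r_c(y)$ is an average of independent centered variables bounded by $1$, so
\begin{equation}\label{eq:correlation}
\EE\,r_c(y)^6\le CM_n^{-3}\;.
\end{equation}
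Using pointwise products, define
\[
u_n=\sum_{c\in\cells_n}\omega_c\,(\zeta_c\circ\ell_c)\,\psi_c\;,\qquad
a_n=\sum_{c\in\cells_n}\omega_c^{-1}(\zeta_c\circ\ell_c)\,f_c\;.
\]

\begin{lemma}\label{lem:series}
The series $u=\sum u_n$ and $a=\sum a_n$ converge in $\FA(\Gamma)$ and $C_r^*(\Gamma)$, respectively, almost surely and in mean square. Moreover
\[
\EE\langle u,a\rangle=0\;,\qquad\EE\bigl(u(g)a(g)\mid\theta\bigr)=\mu(g)\quad(g\in\Gamma)\;.
\]
\end{lemma}

\begin{proof}
Multiplication by $\zeta_{c,k}\circ\ell_c$ increases $\norm{\psi_c}_\FA$ and $\norm{f_c}$ by a factor of at most $|\xi_{c,k}|+|\xi'_{c,k}|$. So the triangle inequality gives
\[
(\EE\norm{u_n}_\FA^2)^{1/2}\le C\sum_{c\in\cells_n}\omega_cM_n^{1/2}\le C2^{-n/2}\;.
\]
Next, $a_n$ is the sum of the independent centered terms
\[
X_{c,k}=2^{-n/2}\beta_c^{-1}(\zeta_{c,k}\circ\ell_c)f_c\;,\qquad\norm{X_{c,k}}\le2^{-n/2}(|\xi_{c,k}|+|\xi'_{c,k}|)\;.
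\]
The usual bound for a maximum of Gaussians gives $\EE\max\norm{X_{c,k}}^2\le C2^{-n}\log(M_n\#\cells_n)$. Since $\EE\,\zeta_{c,k}(y)\zeta_{c,k}(y')=\delta_{y,y'}$, we have
\[
\EE X_{c,k}^*X_{c,k}=2^{-n}\beta_c^{-2}\sum_y f_{c,y}^*f_{c,y}\;,\qquad f_{c,y}=f_c1_{\{\ell_c=y\}}\;.
\]
By \eqref{eq:cell} this has norm $\preceq1/L_n$, and the same holds for $\EE X_{c,k}X_{c,k}^*$. So the quantity $v$ of Lemma~\ref{lem:randomsum} is $\preceq M_n/L_n$. As $\log R_n\le2n^2$, that lemma gives $(\EE\norm{a_n}^2)^{1/2}\le n^32^{-n/2}$ for large $n$. This proves convergence.

Different cells are independent, and $\psi_c=1$ on $\supp f_c$. So $\EE\langle u_n,a_{n'}\rangle=0$ for $n\ne n'$, and
\[
\EE\langle u_n,a_n\rangle=\sum_g\bigl(\mu_n(g)-\mu_{n+1}(g)\bigr)=0\;.
\]
Mean square convergence gives $\EE\langle u,a\rangle=0$. For the same reasons $\EE(u(g)a(g)\mid\theta)=\sum_cf_c(g)$, which is $\mu(g)$ by \eqref{eq:telescope}.
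\end{proof}

\subsection{Conditioning on small values}

Let $D=\bigcup_c\supp f_c$, which contains $\supp a$. By Lemmas~\ref{lem:cell} and~\ref{lem:shells}, each $g\in D$ lies in finitely many boxes and in at least one. Assign $g$ to one of these of least cardinality. Let $B^\circ$ be the set of points assigned to $B$, and let $D_n=\bigcup_{B\in\boxes_n}B^\circ$. The finite sets $D_n$ partition $D$.

Given $\theta$, the variables $a(g)$ and $u(g)$ have variances
\[
s_a(g)^2=\sum_c\omega_c^{-2}f_c(g)^2\;,\qquad s_u(g)^2=\sum_c\omega_c^2\psi_c(g)^2\;.
\]
These do not depend on $\theta$ and are positive on $D$. If $g\in B^\circ$ with $B\in\boxes_n$, only cells of level between $n-C$ and $n+C$ contribute. So \eqref{eq:cell} and the minimality of $\#B$ give
\begin{equation}\label{eq:variances}
s_a(g)\preceq M_n^{1/2}/\#B\;,\qquad s_u(g)\preceq M_n^{-1/2}\;.
\end{equation}
From now on $n$ is so large that $D_n\cap\supp\mu=\emptyset$. By Lemma~\ref{lem:series}, for $g\in D_n$ the vector
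\[
Z_g=\bigl(a(g)/s_a(g),\ u(g)/s_u(g)\bigr)
\]
is then, given $\theta$, a standard Gaussian vector in $\RR^2$.

Let $\rho_n$ be the indicator function of $[-\eta_n,\eta_n]$ divided by the standard Gaussian measure of that interval. Define functions supported in $D_n$ by
\[
b_n(g)=a(g)\,\rho_n\bigl(u(g)/s_u(g)\bigr)\;,\qquad z_n(g)=b_n(g)-a(g)\qquad(g\in D_n)\;.
\]
The next lemma is the central estimate. It shows that moving $a$ onto the set where $u$ is small costs very little in the reduced norm.

\begin{lemma}\label{lem:conditioning}
$(\EE\norm{z_n}^4)^{1/4}\preceq\eta_n^{-1}M_n^{-1/4}$.
\end{lemma}

\begin{proof}
Since $\#\boxes_n\preceq1$, it suffices to estimate $F=z_n1_{B^\circ}$ for one box $B$. We identify $B$ with its parameter set, a product of at most three intervals. The reduced norm of $F$ is then the supremum of its Fourier transform. As $F$ is real, the Cauchy--Schwarz inequality gives
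\begin{equation}\label{eq:fourth}
\norm F^4\le\norm{F*F^*}_1^2\le8\,\#B\sum_{g_1-g_2=g_3-g_4}F(g_1)F(g_2)F(g_3)F(g_4)\;.
\end{equation}
The sum has at most $(\#B)^3$ terms. On $B^\circ$ we have $F(g)=s_a(g)\Phi(Z_g)$, where
\[
\Phi(x,y)=x\,(\rho_n(y)-1)\;.
\]
For the standard Gaussian measure $\norm\Phi_4\le C/\eta_n$. Also $\Phi$ is orthogonal to all polynomials of degree at most two, because it is odd in $x$, even in $y$, and $\rho_n$ has mean $1$.

Call a cell $c$ \emph{relevant} if $\supp\psi_c$ meets $B$. The number of relevant cells is $\preceq1$. Call a quadruple in \eqref{eq:fourth} \emph{good} if $\ell_c(g_1),\dots,\ell_c(g_4)$ are distinct for every relevant $c$. By Lemma~\ref{lem:shells} each of these $\ell_c$ is a nonconstant affine function, so it takes equal values on at most $(\#B)^2/L_n$ pairs. Prescribing two members of a quadruple leaves at most $\#B$ choices for the rest. Hence the number of quadruples that are not good is $\preceq(\#B)^3/L_n$. For those in $B^\circ$ we use H\"older's inequality, $|\EE\prod_j\Phi(Z_{g_j})|\le C\eta_n^{-4}$.

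For a good quadruple in $B^\circ$ let $r$ be the maximum of $|r_c(\ell_c(g_j)-\ell_c(g_k))|$ over all relevant $c$ and $j\neq k$. By \eqref{eq:correlation}, $\EE r^6\preceq M_n^{-3}$. Given $\theta$, all covariances between a coordinate of $Z_{g_j}$ and one of $Z_{g_k}$ have modulus at most $r$. For example, by Cauchy--Schwarz,
\[
\bigl|\EE(a(g_j)u(g_k)\mid\theta)\bigr|\le r\sum_c|f_c(g_j)|\,\psi_c(g_k)\le r\,s_a(g_j)s_u(g_k)\;,
\]
and the other cases are the same. Applying Lemma~\ref{lem:gaussian} conditionally on $\theta$ and then averaging, we get $|\EE\prod_j\Phi(Z_{g_j})|\preceq\eta_n^{-4}M_n^{-3}$.

Substituting these bounds and \eqref{eq:variances} into \eqref{eq:fourth} gives
\[
\EE\norm F^4\preceq M_n^2\,\eta_n^{-4}\,(M_n^{-3}+L_n^{-1})\preceq\eta_n^{-4}M_n^{-1}\;.\qedhere
\]
\end{proof}

\subsection{Disjoint supports}

\begin{theorem}\label{thm:main}
Both $\SL_3(\ZZ)$ and $\Sp_4(\ZZ)$ have obstructing pairs.
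\end{theorem}

\begin{proof}
By \eqref{eq:variances} there are deterministic numbers $0<\eta_n'\preceq\eta_nM_n^{-1/2}$ such that $|u|\le\eta_n'$ on $\supp b_n$. Since the coordinates of $Z_g$ are independent,
\[
\EE\norm{b_n}_1\le\sum_{g\in D_n}s_a(g)\preceq M_n^{1/2}\;.
\]
So $\EE(\eta_n'\norm{b_n}_1\log R_n)\preceq\eta_n$. Choose first $\kappa$ and then, using Lemma~\ref{lem:conditioning}, $\kappa'$, so that for all large $n$
\begin{equation}\label{eq:choice}
\EE\bigl(\eta_n'\norm{b_n}_1\log R_n\bigr)\le4^{-n}\;,\qquad(\EE\norm{z_n}^2)^{1/2}\le2^{-n}\;.
\end{equation}

For a large $n_1$ let $b=a+\sum_{n>n_1}z_n$. This is almost surely an element of $C_r^*(\Gamma)$. It is supported in $D$ and agrees with $b_n$ on $D_n$ for $n>n_1$. By \eqref{eq:choice}, $\EE\sum_g|u(g)b(g)|<\infty$. For $g\in D_n$ with $n>n_1$, independence gives $\EE\,u(g)b(g)=0=\mu(g)$. At all other points $b(g)=a(g)$, so $\EE\,u(g)b(g)=\mu(g)$ there too. Hence, by Lemma~\ref{lem:series},
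\[
\EE\sum_gu(g)b(g)=1\;,\qquad|\EE\langle u,b\rangle|\le2^{-n_1}(\EE\norm u_\FA^2)^{1/2}\;.
\]
Fix $n_1$ so large that the last quantity is less than $1$. Let
\[
\delta_n=\bigl(C_0\,\eta_n'\norm{b_n}_1\log R_n\bigr)^{1/2}\;,
\]
with $C_0$ as in Lemma~\ref{lem:thinning}. By \eqref{eq:choice}, $\sum\delta_n<\infty$ almost surely. We can therefore fix an outcome for which $u\in\FA(\Gamma)$, $b\in C_r^*(\Gamma)$, the series $\sum\delta_n$ and $\sum_g|u(g)b(g)|$ converge, and
\[
\Delta:=\langle u,b\rangle-\sum_gu(g)b(g)\neq0\;.
\]

For $n>n_1$, Lemma~\ref{lem:thinning} gives a function $b_n'$ whose support $U_n$ is contained in $D_n$, with $\norm{b_n'-b_n}\le\delta_n$ and $\norm{u1_{U_n}}_\FA\le2\delta_n$. For $k>n_1$ let $D_{\le k}=\bigcup_{n\le k}D_n$, a finite set, and put
\[
u^{(k)}=u-\sum_{n>k}u1_{U_n}\;,\qquad b^{(k)}=b+\sum_{n>k}(b_n'-b_n)\;,\qquad a^{(k)}=b^{(k)}-b1_{D_{\le k}}\;.
\]
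Then $u^{(k)}\to u$ in $\FA(\Gamma)$ and $b^{(k)}\to b$ in $C_r^*(\Gamma)$. The support of $a^{(k)}$ is $\bigcup_{n>k}U_n$, and $u^{(k)}$ vanishes there. Finally $u^{(k)}=u$ on $D_{\le k}$, so
\[
\langle u^{(k)},a^{(k)}\rangle=\langle u^{(k)},b^{(k)}\rangle-\sum_{g\in D_{\le k}}u(g)b(g)\longrightarrow\Delta\;.
\]
Thus $(a^{(k)},u^{(k)})$ is an obstructing pair for all large $k$.
\end{proof}

\section{Groups versus localizable completions}\label{sec:consequences}

In this section $\Lambda$ is any countable group containing a copy of a finite index subgroup of $\SL_3(\ZZ)$ or $\Sp_4(\ZZ)$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:subgroups} it has an obstructing pair $(a,u)$. We write $U=\supp a$.

This class includes every arithmetic subgroup of a connected almost $\QQ$-simple group $\mathbf G$ of $\QQ$-rank at least two. Indeed, there is a $\QQ$-homomorphism with finite kernel from $\SL_3$ or $\Sp_4$ to $\mathbf G$ \cite[I.1.6.2]{Mar}. It embeds a sufficiently small torsion-free congruence subgroup into the given arithmetic group.

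\subsection{Transformation groupoids}

\begin{theorem}\label{thm:arithmetic}
Let $\Lambda$ act on a compact metrizable space $X$, preserving a probability measure. Then no compatible completion $A$ of $C_c(\Lambda\ltimes X)$ is localizable, and none of the associated maps $p$ is semiopen. In particular this applies to $\Lambda$ itself, by taking $X$ to be a point.
\end{theorem}

\begin{proof}
We need only consider $A=C(X)\rtimes_r\Lambda$, which contains $C_r^*(\Lambda)$. Integrating the coefficients against the invariant measure defines a conditional expectation $\mathcal E:A\to C_r^*(\Lambda)$. The continuous functional $\langle u,\mathcal E(\cdot)\rangle$ vanishes on $C_c(U\times X)$, because $u$ vanishes on $U$, and it does not vanish at $a$. So $a\in\gamma(U\times X)\setminus p^*(U\times X)$. The statement about $p$ follows from Theorem~\ref{thm:semiopen}.
\end{proof}

\begin{corollary}\label{cor:range}
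Let $\Gamma$ be $\SL_{k+1}(\ZZ)$ or $\Sp_{2k}(\ZZ)$ with $k\ge1$, and let $A$ be a compatible completion of $\CC\Gamma$. The following conditions are equivalent:
\begin{enumerate}
\item $A$ is localizable;
\item $p:\Max A\to\Omega(\Gamma)$ is semiopen;
\item $A=C_r^*(\Gamma)$ and $k=1$.
\end{enumerate}
\end{corollary}

\begin{proof}
In view of Theorems~\ref{thm:semiopen} and~\ref{thm:arithmetic}, it remains to see that $C_r^*(\SL_2(\ZZ))$ is localizable. This group is virtually free and so has the AP. Therefore every element of its reduced C*-algebra is a norm limit of its pointwise products with finitely supported functions \cite{CN}.
\end{proof}

\begin{corollary}\label{cor:principal}
There is a second countable, Hausdorff, principal and minimal \'etale groupoid, with the Cantor set as unit space, whose convolution algebra has no localizable completion.
\end{corollary}

\begin{proof}
Let $\SL_3(\ZZ)$ act on its profinite completion by translations. The action is free and minimal, and it preserves Haar measure.
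\end{proof}

A minimal groupoid is inner exact, so inner exactness does not imply localizability. These examples also show that in \cite[Theorem 4.8]{Res} compactness of $G$ cannot be weakened to compactness of its unit space, even for groups or for principal minimal groupoids.

\subsection{Spectral synthesis}

\begin{theorem}\label{thm:eymard}
The function $u$ is not in the closure of $u\FA(\Lambda)$, and $U$ is not a set of spectral synthesis for $\FA(\Lambda)$. The element $a$ is not even in the weak*-closed span of $\lambda(U)$.
\end{theorem}

\begin{proof}
The functional $\langle\cdot,a\rangle$ annihilates the closure $J$ of the finitely supported functions that vanish on $U$. So $u\notin J$, although $u$ vanishes on $U$. Finitely supported functions are dense in $\FA(\Lambda)$, so $\overline{u\FA(\Lambda)}\subset J$. The last statement holds because $u$ is a normal functional that annihilates $\lambda(U)$.
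\end{proof}

The spectral theorem for bimodules of \cite{MSS} asserts that, in the von Neumann algebra of a countable measured equivalence relation, each weak*-closed bimodule over the Cartan subalgebra consists of all the operators supported on some measurable subset of the relation.

\begin{theorem}\label{thm:mss}
For every essentially free probability measure preserving action of $\Lambda$ on a standard space $X$, the spectral theorem for bimodules fails for $L^\infty(X)\subset L^\infty(X)\rtimes\Lambda$.
\end{theorem}

\begin{proof}
Let $\mathcal M$ be the weak*-closed span of the spaces $L^\infty(X)\lambda(g)$ with $g\in U$. It is a bimodule. If it consisted of all the operators supported on some subset of the orbit relation, that subset would contain the graph of each $g\in U$ up to null sets, and then $a\in\mathcal M$. But the composition of $u$ with the trace preserving expectation onto the group von Neumann algebra is a normal functional that vanishes on $\mathcal M$ and not at $a$.
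\end{proof}

We have not characterized the groups whose reduced C*-algebras are localizable. In particular we do not know whether they are exactly the groups with the AP. The construction above depends on unipotent subgroups, and it does not apply to cocompact lattices in $\SL_3(\RR)$.

\appendix

\section{Random sums in reduced C*-algebras}

Here $\Gamma$ is as in section~\ref{sec:cells} and $R\ge2$. The first lemma is a quantitative instance of operator norm localization \cite{CTWY}.

\begin{lemma}\label{lem:localization}
There is an absolute constant $C_1$ such that, if $\Pi$ is the projection onto $\ell^2(\Gamma_{R^{C_1}})$, then $\norm f\le C\norm{\Pi\lambda(f)\Pi}$ for all $f$ supported in $\Gamma_R$.
\end{lemma}

\begin{proof}
Write $\SL_m(\RR)=KP$, where $K=\mathrm{SO}(m)$ and $P$ is the group of upper triangular matrices with positive diagonal. Let $\mathsf D(R)\subset P$ be the set of diagonal matrices with entries in $[1/R,R]$. Let $\mathsf N(R)\subset P$ be the set of unipotent matrices whose $(i,j)$ entry has modulus at most $R^{j-i}$. Then $\mathsf N(R)\mathsf N(R)\subset\mathsf N(2R)$. Put
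\[
F=\mathsf D(R)\mathsf N(R^4)\;,\qquad F'=\mathsf D(R^2)\mathsf N(2R^4)\;.
\]
An element $b\in P$ with $|b|\le R$ lies in $\mathsf D(R)\mathsf N(R^2)$, and conjugation by $\mathsf D(R)$ maps $\mathsf N(R^2)$ into $\mathsf N(R^4)$. So $bF\subset F'$. Since $|\cdot|$ is $K$-bi-invariant, $\Gamma_RKF\subset KF'$. In the coordinates (diagonal)$\cdot$(unipotent), left Haar measure on $P$ is the product of the two Haar measures. So the ratio $\operatorname{vol}F'/\operatorname{vol}F$ depends only on $m$.

For $b\in P$ let $V_b=\Gamma\cap KFb$ and $V_b'=\Gamma\cap KF'b$, so that $V_b\subset V_b'$. If $g,g_0\in V_b'$ then $gg_0^{-1}\in KF'F'^{-1}K$, so $V_b'$ lies in a right translate of $\Gamma_{R^{C_1}}$ for a suitable $C_1$. As $\lambda(f)$ commutes with right translations, every $\xi\in\ell^2(\Gamma)$ satisfies
\[
\norm{1_{V_b}\lambda(f)\xi}_2=\norm{1_{V_b}\lambda(f)1_{V_b'}\xi}_2\le\norm{\Pi\lambda(f)\Pi}\,\norm{1_{V_b'}\xi}_2\;.
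\]
Square this and integrate over $b$ with respect to right Haar measure. For $g=kb_0\in\Gamma$ the set of $b$ with $g\in V_b$ is $F^{-1}b_0$, whose measure is $\operatorname{vol}F$, and similarly for $F'$. We obtain
$\operatorname{vol}F\,\norm{\lambda(f)\xi}_2^2\le\operatorname{vol}F'\,\norm{\Pi\lambda(f)\Pi}^2\norm\xi_2^2$.
\end{proof}

\begin{lemma}\label{lem:randomsum}
Let $X_1,\dots,X_k$ be independent centered square integrable random functions supported in $\Gamma_R$, and let $v=\sum_j\max(\norm{\EE X_j^*X_j},\norm{\EE X_jX_j^*})$. Then
\[
\Bigl(\EE\Bigl\|\sum_jX_j\Bigr\|^2\Bigr)^{1/2}\le C\log R\,\Bigl(v^{1/2}+\bigl(\EE\max_j\norm{X_j}^2\bigr)^{1/2}\Bigr)\;.
\]
\end{lemma}

\begin{proof}
For independent centered random $l\times l$ matrices with sum $Z$, \cite[Theorem I]{Tro} states that
\[
(\EE\norm Z^2)^{1/2}\le\bigl(c_l\max(\norm{\EE Z^*Z},\norm{\EE ZZ^*})\bigr)^{1/2}+c_l\bigl(\EE\max_j\norm{X_j}^2\bigr)^{1/2}\;,
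\]
where $c_l=4(1+2\lceil\log2l\rceil)$. Apply this to the compressions $\Pi\lambda(X_j)\Pi$, for which $l\le R^C$. Compression does not increase $v$ or the norms, so Lemma~\ref{lem:localization} finishes the proof.
\end{proof}

The next lemma is an application of Maurey's empirical method.

\begin{lemma}\label{lem:thinning}
There is an absolute constant $C_0$ with the following property. Let $b$ be supported in $\Gamma_R$, let $u$ be a function with $|u|\le\eta$ on $\supp b$, where $\eta>0$, and put $\delta=(C_0\eta\norm b_1\log R)^{1/2}$. Then there is $b'$ with $\supp b'\subset\supp b$, $\norm{b-b'}\le\delta$ and $\norm{u1_{\supp b'}}_\FA\le2\delta$.
\end{lemma}

\begin{proof}
Assume $b\ne0$. Sample $g_1,\dots,g_k$ independently with law $|b|/\norm b_1$, and put $b'=k^{-1}\norm b_1\sum_j\operatorname{sgn}(b(g_j))\delta_{g_j}$. Then $b'-b$ is a sum of $k$ independent centered terms of norm at most $2\norm b_1/k$. By Lemma~\ref{lem:randomsum}, some outcome has $\norm{b'-b}\le\tau/\sqrt k$, where $\tau=C_0\norm b_1\log R$. We take $C_0$ large enough that also $\tau\ge\norm b$. If $\tau\le\delta$, the function $b'=0$ will do. Otherwise take $k=\lceil\tau^2/\delta^2\rceil$. Then $\norm{b'-b}\le\delta$ and
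$\norm{u1_{\supp b'}}_2\le\eta\sqrt k\le2\eta\tau/\delta=2\delta$.
\end{proof}

\section{A Gaussian inequality}

Bounds of the following kind are standard for functions of a given Hermite rank. We include a proof based on hypercontractivity.

\begin{lemma}\label{lem:gaussian}
Let $Z_1,\dots,Z_4$ be jointly Gaussian, each a standard Gaussian vector in $\RR^2$. Suppose that all covariances between coordinates of distinct $Z_j$ have modulus at most $r$. If $\Phi$ is in $L^4$ of the standard Gaussian measure on $\RR^2$ and is orthogonal to the polynomials of degree at most two, then
\[
\Bigl|\EE\prod_{j=1}^4\Phi(Z_j)\Bigr|\le(18r)^6\norm\Phi_4^4\;.
\]
\end{lemma}

\begin{proof}
For $r=0$ the $Z_j$ are independent, and for $r\ge1/18$ we use H\"older's inequality. Otherwise put $\tau=6r$. The covariance matrix of $Z=(Z_j)$ is $I+\Sigma$, where $\Sigma$ has zero diagonal blocks and $\norm\Sigma\le\tau$. So $Z$ has the law of $\sqrt\tau Z'+\sqrt{1-\tau}Z''$, where $Z'$ and $Z''$ are independent centered Gaussian vectors with covariances $I+\Sigma/\tau$ and $I$. Each $Z_j'$ is standard.

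Let $\mathsf U_s$ be the Ornstein--Uhlenbeck operator that multiplies Hermite polynomials of degree $k$ by $s^k$. Nelson's theorem \cite{Nel} states that $\mathsf U_{1/\sqrt3}$ is a contraction from $L^2$ to $L^4$. Integrating over $Z''$ and applying H\"older's inequality and this theorem, we get
\[
\Bigl|\EE\prod_j\Phi(Z_j)\Bigr|=\Bigl|\EE\prod_j(\mathsf U_{\sqrt\tau}\Phi)(Z_j')\Bigr|
\le\norm{\mathsf U_{\sqrt\tau}\Phi}_4^4\le\norm{\mathsf U_{\sqrt{3\tau}}\Phi}_2^4\le(3\tau)^6\norm\Phi_2^4\;.
\]
The last step uses that $\Phi$ has no Hermite components of degree less than three.
\end{proof}

\end{document}
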